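\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem*{mainthm}{The Main Theorem}
\newtheorem*{hypthm}{The Hyperbolization Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\ff}{{\mathbb F}_2}
\newcommand{\gs}{\sigma}
\newcommand{\gD}{\Delta}
\newcommand{\theh}{\theta_3^H}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\sq}{\operatorname{Sq}^1}
\newcommand{\cat}{{\mathrm{CAT}}}

\begin{document}

\title{Aspherical manifolds with no triangulable finite cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By work of Galewski--Stern, Matumoto and Manolescu, every dimension $\ge 5$ contains closed manifolds that cannot be triangulated. Davis, Fowler and Lafont found aspherical examples in dimensions $\ge 6$; Davis and Januszkiewicz had earlier found them in dimension $4$. We show that for $n=4$ and for each $n\ge 7$ there is a closed aspherical $n$-manifold none of whose finite covers can be triangulated. No such manifold exists for $n\le 3$ or $n=5$. For $n=6$ we prove that one exists if and only if every homology $3$-sphere of Rokhlin invariant one has infinite order in the homology cobordism group. The main tool is a hyperbolization procedure for arbitrary compact topological manifolds of dimension $\ge 6$. It also shows that a closed aspherical manifold of dimension $\ge 5$ which bounds must bound an aspherical manifold, answering a question of Davis, Fowler and Lafont in these dimensions. We do not decide whether every closed aspherical $5$-manifold can be triangulated.
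\smallskip

\noindent
\textbf{AMS classification numbers}. Primary: 57Q15, 20F65. Secondary: 20E26, 20F67.
\end{abstract}

\section{Introduction}\label{intro}

Write $\theh$ for the homology cobordism group of oriented PL homology $3$-spheres and $\mu:\theh\to\zz/2$ for the Rokhlin homomorphism. A topological manifold $M$ has a Kirby--Siebenmann class $\gD(M)\in H^4(M;\zz/2)$. In dimensions $\ge 6$ the vanishing of this class is equivalent to the existence of a PL structure, even if $M$ is noncompact or has boundary \cite[Essay~IV]{ks}. Galewski--Stern \cite{gs} and Matumoto \cite{matumoto} proved that a closed manifold of dimension $\ge 5$ is homeomorphic to a simplicial complex exactly when $\gD$ lifts through $\mu$ to $H^4(M;\theh)$. Equivalently, the Bockstein $\beta(\gD)\in H^5(M;\Ker\mu)$ must vanish.

Manolescu \cite{mano} proved that no element of order $2$ in $\theh$ has $\mu=1$. As far as we know, the following stronger assertion is open:
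\begin{equation}\label{star}
\text{every $\Sigma\in\theh$ with $\mu(\Sigma)=1$ has infinite order.}\tag{$*$}
\end{equation}
If $M$ is closed and triangulable, then $\gD$ lifts to a class with coefficients in a finitely generated subgroup of $\theh$. Split this subgroup into cyclic summands. Manolescu's theorem shows that the restriction of $\mu$ to it factors through $\zz/4$, and \eqref{star} would show that it factors through $\zz$. So, writing $\delta$ for the integral Bockstein, we have two tests for a closed manifold $M$ of dimension $\ge 5$.
\begin{enumerate}[\upshape (A)]
\item If $\sq(\gD)\ne 0$, then $M$ cannot be triangulated.
\item If \eqref{star} holds and $\delta(\gD)\ne0$ in $H^5(M;\zz)$, then $M$ cannot be triangulated.
\end{enumerate}

The first closed aspherical manifolds known to be nontriangulable were the $4$-manifolds of Davis--Januszkiewicz \cite{dj}; see \cite{brr} for examples with word hyperbolic fundamental group. Davis, Fowler and Lafont \cite{dfl} then gave examples in every dimension $\ge 6$. Lafont and Ruffoni \cite[Theorem~5.12]{lr} showed that the latter can be chosen with hyperbolic, virtually compact special fundamental group. They observed that the covers of odd degree remain nontriangulable and asked whether some finite cover can be triangulated. For those manifolds the answer is yes. Their groups are good in Serre's sense \cite{mz}, so $\gD$ vanishes in a finite cover. We construct manifolds for which no finite cover helps.

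\begin{mainthm}
\begin{enumerate}[\upshape (i)]
\item For $n=4$ and for each $n\ge 7$ there is a closed aspherical $n$-manifold none of whose finite covers can be triangulated.
\item For $n=6$ there is such a manifold if and only if \eqref{star} holds. If \eqref{star} fails, then every closed $6$-manifold has a triangulable finite cover.
\end{enumerate}
\end{mainthm}

The other dimensions contain no examples, since manifolds of dimension $\le 3$ and closed orientable $5$-manifolds are triangulable (for the latter, see \cite{sieb,gs}).

Gromov's hyperbolization \cite{gromov,dj}, like its strict \cite{cd} and relative \cite{djw,bel} versions, takes a triangulation as input. Our main step is to dispense with the triangulation. Call a space \emph{aspherical} if each of its components is, and call a subspace \emph{incompressible} if each of its components is $\pi_1$-injective. Degrees of maps are taken with coefficients twisted by $w_1$.

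\begin{hypthm}
Let $M$ be a compact connected topological $n$-manifold, $n\ge 6$. Let $W\subset M$ be a compact, aspherical, locally flat submanifold of codimension $0$, possibly empty, which contains a neighborhood of $\partial M$. Then there are a compact connected aspherical $n$-manifold $N$, containing $W$ as an incompressible submanifold and with $\partial N=\partial M$, and a degree one map $f:N\to M$ which is the identity on $W$ and pulls back $w_1$ and $\gD$. Moreover, any one of the following can be arranged.
\begin{enumerate}[\upshape (1)]
\item $N$ is cobordant to $M$ relative to the boundary.
\item If the components of $W$ have word hyperbolic fundamental groups, then so does $N$.
\item If $M$ is closed, $j<n$, $\Lambda$ is any abelian group, and $x\in H^j(M;\Lambda)$ stays nonzero in every finite cover of $M$, then $f^*x$ stays nonzero in every finite cover of $N$.
\end{enumerate}
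\end{hypthm}

Taking $W$ to be empty, or a collar of $\partial M$, gives the next statement. Its second part answers the question in Remark~(c) of the arXiv version of \cite{dfl} in dimensions $\ge 5$.

\begin{corollary}
Every closed topological manifold of dimension $\ge 6$ is cobordant to an aspherical manifold. If a closed aspherical manifold of dimension $\ge 5$ bounds, then it is the incompressible boundary of a compact aspherical manifold.
\end{corollary}

The proof develops an idea from \cite{dfl}: after hyperbolizing one piece, use Kirby--Siebenmann theory to put a new, unrelated PL structure on its boundary, and then hyperbolize the next piece relative to that boundary. We do this once for each chart of $M$. Dimension $4$ requires a separate construction, which produces a manifold with no nontrivial connected finite cover at all.

\section{The construction}

\paragraph{The manifolds to be hyperbolized.}
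By Freedman's classification \cite[\S10.1]{fq}, there is a closed simply connected $4$-manifold $X$ with form $\langle1\rangle\oplus\langle-1\rangle$ and $\gD(X)\neq0$, and it has an orientation-reversing homeomorphism. Let $T\to S^1$ be the mapping torus. As $w_1(T)$ is dual to the fiber, Wu's formula gives $\sq(\gD(T))=w_1(T)\cup\gD(T)\ne0$. This example is due to Kronheimer (see \cite{manolec}).

\begin{lemma}\label{l:models}
\begin{enumerate}[\upshape (i)]
\item For each $n\ge 6$ there is a closed orientable $n$-manifold with $\sq(\gD)\ne0$. For $n\ge7$ it can be taken simply connected.
\item There is a closed $6$-manifold such that $\delta(\gD)\ne0$ in every finite cover.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\lambda$ be the orientation line bundle of $T$. The disk bundle of $\lambda\oplus\mathbb R^{n-6}$ is an orientable $n$-manifold whose Kirby--Siebenmann class restricts to $\gD(T)$. Take its double. When $n\ge 7$ the sphere bundle is connected and its fundamental group maps onto $\pi_1(T)=\zz$, so we can kill $\pi_1$ with a $2$-handle before doubling.

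(ii) Let $K$ be the presentation complex of $\langle x,y\mid xyx^{-1}=y^3\rangle=\zz[1/3]\rtimes\zz$. A connected finite cover $K'$ has $b_1=1$ and Euler characteristic $0$, so $H_2(K';\zz)=0$. On the other hand, $H_2(K;\zz/2)=\zz/2$. Represent its generator $z$ by a map from a closed connected surface $F$. After adding a summand $\mathbb{RP}^2$ which maps to a point, if necessary, we have $w_1(F)^2=0$. Then $w_1(F)$ is induced by a map $F\to S^1$.

Pull $T$ back along this map. The result is an orientable $6$-manifold $M$ which fibers over $F$ with fiber $X$. Since $\gD(M)$ is nonzero on the fiber, the composite $g:M\to F\to K$ satisfies
\[
g_*(\gD(M)\cap[M])=z .
\]
This equation is invariant under bordism over $K$. So, by oriented surgeries on $0$-spheres and circles, we may assume that $g$ is an isomorphism on $\pi_1$. Every connected finite cover $M'$ is now pulled back from some $K'$. The class $\gD(M')\cap[M']$ maps to the transfer of $z$, which is the sum of all the $2$-cells of $K'$ and so is nonzero. Since $H_2(K';\zz)=0$, the class $\gD(M')$ has no integral lift.
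\end{proof}

\paragraph{Hyperbolization.}
We shall often use Whitehead's \emph{gluing lemma}: if two aspherical spaces are glued along an aspherical subspace which is incompressible in both, then the union is aspherical and both spaces are incompressible in it. The same holds for graphs of spaces.

Let $K$ be a finite simplicial complex of dimension $\le n$. A \emph{hyperbolization} of $K$ will mean a polyhedron $h(K)$ which is a union of compact subpolyhedra $h(\gs)$, one for each simplex $\gs$, with the four properties below. The $h(\gs)$ are the \emph{blocks}, and $h(J)$ denotes the union of the blocks over a subcomplex $J$.
\begin{enumerate}[\upshape (a)]
\item $h(\gs)\cap h(\tau)=h(\gs\cap\tau)$. The block $h(\gs)$ is a PL manifold of dimension $\dim\gs$ with boundary $h(\partial\gs)$. It is a point if $\dim\gs=0$ and is connected if $\dim \gs=n$.
\item $h(\gs)$ is aspherical and its boundary is incompressible.
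\item An orientation of $\gs$ determines one of $h(\gs)$, compatibly with boundaries. There is a map $h(K)\to K$ taking each block to its simplex with degree one.
\item $h(\gs)$ has the same link in $h(K)$ as $\gs$ has in $K$. In particular, each vertex has a neighborhood in $h(K)$ which is identified, block by block, with the cone on its link in $K$.
\end{enumerate}
Two standard choices are available. Gromov's blocks \cite[\S4c]{dj} exist in all dimensions and are all connected. (His hyperbolized simplex is $Y\times S^1$ cut open along half of $Y$, where $Y$ is the hyperbolized boundary of the simplex.) With the blocks of Charney and Davis, every $h(J)$ is piecewise hyperbolic and locally $\cat(-1)$; see \cite[Theorem~7.6]{cd} and \cite[\S2]{bel}. Note also that any $n$-dimensional block may be exchanged for another connected oriented aspherical PL manifold with the same incompressible boundary.

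Given a subcomplex $L\subset K$, let $\widehat K=K\cup c(L)$, with cone point $v$. Following \cite{djw}, let $H(K,L)$ be $h(\widehat K)$ with a small open conical neighborhood of $v$ removed. It contains $L$ as the link of $v$, and it contains $H(J,J\cap L)$ for each subcomplex $J\subset K$. There is a map $H(K,L)\to K\cup(L\times I)$ which takes each block, truncated or not, to the corresponding cell. Collapsing $L\times I$ onto $L$ gives a map
\[
f:H(K,L)\to K
\]
which is the identity on $L$ and sends $H(J,J\cap L)$ into $J$. If $B$ is a compact PL $n$-manifold, then $H(B,\partial B)$ is a PL manifold with boundary $\partial B$, and $f$ pulls back $w_1$ and has degree one. More generally, if $\partial B$ is the union of two codimension $0$ submanifolds $L$ and $L'$ with common boundary, then $H(B,L)$ is a PL manifold with boundary $L\cup H(L',\partial L')$.

The next lemma is a form of the main result of \cite{djw}. We prove it because we need it for nonstandard blocks. Note that $L$ is not assumed to be aspherical, or incompressible in $Y$.

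\begin{lemma}\label{l:rel}
For each subcomplex $J\subset K$, the space $h(J)$ is aspherical and incompressible in $h(K)$. If $Y$ is a compact aspherical ANR containing $L$, then $Y\cup_L H(K,L)$ is aspherical, and $Y$ and each $Y\cup H(J,J\cap L)$ are incompressible in it.
\end{lemma}

\begin{proof}
For the first assertion, induct on the number of simplices of $K$. If $J\neq K$, choose a maximal simplex $\gs\notin J$ and let $K_0=K\setminus\{\gs\}$. By induction, $h(J)$ and $h(\partial\gs)$ are aspherical and incompressible in the aspherical space $h(K_0)$. Now apply (b) and the gluing lemma to $h(K_0)\cup h(\gs)$.

For a subcomplex $P\subset\widehat K$ containing $v$, let $Y_P$ be the union of $Y$ and the truncated blocks over $P$. Collapsing $Y$ to a point gives a map $Y_P\to h(P)$. Truncation removes at most a half-ball at a boundary point of a block. So adding a simplex $\gs$ to $P$ attaches a copy of $h(\gs)$ to $Y_P$ along $h(\partial\gs)$. The composite $h(\partial\gs)\to Y_P\to h(P)$ is homotopic to the inclusion, which is incompressible by the first assertion. Hence the attaching map is incompressible, and the gluing lemma applies. Starting from $Y_{\{v\}}=Y$, add first the simplices of $J\cup c(J\cap L)$ and then the others.
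\end{proof}

The following is a variant of Belegradek's theorem \cite[Theorem~1.1]{bel}, which treats the case $Y=L$.

\begin{lemma}\label{l:hyp}
In Lemma~\ref{l:rel}, use the Charney--Davis blocks. If the components of $Y$ have word hyperbolic fundamental groups, then so do those of $Y\cup_LH(K,L)$.
\end{lemma}

\begin{proof}
Consider a component, with fundamental group $\pi$. In its universal cover, collapse each component of the preimage of $Y$ to a point. This gives a simply connected space $Z$ with a cocompact $\pi$-action. The action is free away from the new cone points, whose stabilizers are fundamental groups of components of $Y$. Lift a geodesic triangulation of $h(\widehat K)$ to $Z$. The link of a cone point covers a union of components of the link of $v$, so it is locally finite and $\cat(1)$. Hence $Z$ is $\cat(-1)$, and its $1$-skeleton is a hyperbolic graph \cite[I.7 and II.5]{bh}.

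Fix a small $\varepsilon>0$, and let $u$ be a vertex on an embedded circuit with at most $\ell$ edges. The part of the circuit outside the open $\varepsilon$-ball about $u$ projects to the $\varepsilon$-sphere without increasing in length. So the distance in the link of $u$ between the two edges of the circuit at $u$ is bounded in terms of $\ell$. Given one of these edges, there are therefore only finitely many choices for the other. It follows that each edge lies on only finitely many such circuits; that is, the graph is fine. By \cite[Definition~2]{bow}, $\pi$ is hyperbolic relative to the infinite vertex stabilizers. As these are hyperbolic, so is $\pi$ \cite[Corollary~2.41]{osin}.
\end{proof}

\paragraph{Controlling finite covers.}
Higman's group
\[
\langle x_i,\ i\in\zz/4\mid x_i^{-1}x_{i+1}x_i=x_{i+1}^2\rangle
\]
has no nontrivial finite quotient, its generators have infinite order \cite{higman}, and its presentation complex is aspherical \cite{dv}. For $n\ge4$, let $P^n$ be an orientable PL handlebody with this complex as spine, and let $w\subset\partial P^n$ be a circle representing $x_0$. (Mess \cite{mess} also used thickened complexes to build aspherical manifolds whose groups are not residually finite.)

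Let $n\geq 6$. We modify each $n$-dimensional block of Gromov as follows. Let $Y$ be its boundary. Choose disjoint essential circles in $Y\times 1$ which normally generate $\pi_1(Y)$; they have infinite order, since $Y$ is aspherical. To a tubular neighborhood of each, glue a copy of $P^n$ along a tubular neighborhood of $w$ in $\partial P^n$. This turns $Y\times[0,1]$ into an oriented aspherical cobordism from $Y$ to a manifold $Y'$, and $Y$ is incompressible in it. Since $Y$ bounds, $Y'$ bounds an oriented connected PL manifold $B'$. Attach $H(B',Y')$ along $Y'$. By Lemma~\ref{l:rel}, the result is an admissible $n$-block. By construction, \emph{each of its finite covers is trivial over its boundary}. Call these, together with Gromov's blocks of lower dimension, the \emph{Higman blocks}.

\begin{lemma}\label{l:covers}
Let $B$ be a compact locally flat codimension $0$ submanifold of a closed $n$-manifold $M$, and suppose that $B$ is PL. Form $M_1=(M\setminus\Int B)\cup H(B,\partial B)$ using Higman blocks. Then $f:M_1\to M$ has property \textup{(3)} of the Hyperbolization Theorem.
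\end{lemma}

\begin{proof}
Insert a collar $\partial B\times I$ in $M$, so that we may regard $f$ as taking blocks to cells. Delete from each $n$-cell and each $n$-block the complement of a closed collar of its boundary. This leaves compact manifolds $M^\circ\subset M$ and $M_1^\circ\subset M_1$. We may assume that $f$ restricts to a degree one map $(M_1^\circ,\partial M_1^\circ)\to(M^\circ,\partial M^\circ)$.

Suppose that $f^*x$ vanishes in a finite cover $M_1'\to M_1$. Each block of dimension $<n$ lies in the boundary of an $n$-block, so the cover is trivial over it. As the blocks are connected, each sheet over such a block contains exactly one sheet over each of its faces. Keep the given cover over $M\setminus\Int B$, and use these incidences to attach sheets over the cells of dimension $<n$. This defines a finite cover of $M^\circ$ whose pullback is the given cover of $M_1^\circ$. It extends over the deleted balls to a cover $M'\to M$.

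The lifted map $(M_1')^\circ\to(M')^\circ$ has degree one, so by Poincar\'e duality it is injective on cohomology. Hence $x$ vanishes on $(M')^\circ$. Since $H^j(M',(M')^\circ;\Lambda)=0$ for $j<n$, it vanishes on $M'$.
\end{proof}

\paragraph{Hyperbolizing one chart at a time.}
We can now remove the hypothesis of triangulability.

\begin{proof}[Proof of the Hyperbolization Theorem]
Use Gromov's blocks for (1), the Charney--Davis blocks for (2), and the Higman blocks for (3). Let $C$ be the closure of $M\setminus W$. It is covered by finitely many open sets $U_1,\dots,U_k\subset M$ on each of which $\gD(M)$ vanishes, for instance by charts. We induct on $k$. If $k=0$, then $M=W$ and we take $N=M$.

Suppose $k>0$. The manifold $U=U_1\cap C$, with boundary $U_1\cap\partial C$, has $\gD(U)=0$. Since $n\ge6$, it has a PL structure. Extend this structure over a collar of $\partial U$ in $W$. By taking regular neighborhoods which meet $\partial U$ regularly, choose compact PL submanifolds $B_0\subset B\subset U$ such that
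\begin{itemize}
\item $B_0$ is a neighborhood in $C$ of the compact set $C\setminus(U_2\cup\dots\cup U_k)$, and
\item $B$ is a neighborhood in $C$ of $B_0$.
\end{itemize}
Then $B_0\cap\partial B=B_0\cap W$. Triangulate $B$ with $B_0$ as a subcomplex, and put
\[
M_1:=(M\setminus\Int B)\cup H(B,\partial B),\qquad W_1:=W\cup H(B_0,B_0\cap\partial B).
\]
Then $M_1$ is a compact connected manifold and $W_1$ is a locally flat submanifold of codimension $0$. By Lemma~\ref{l:rel}, $W_1$ is aspherical and $W$ is incompressible in it.

The map $H(B,\partial B)\to B$ extends by the identity to $f_1:M_1\to M$. This map pulls back $w_1$ and has degree one. It also pulls back $\gD$. Indeed, $B$ and $H(B,\partial B)$ are PL manifolds with the same PL boundary. So $\gD(M)$ and $\gD(M_1)$ are both images of the relative Kirby--Siebenmann class in the middle term of
\[
H^4(M,B)\cong H^4(M\setminus\Int B,\partial B)\cong H^4(M_1,H(B,\partial B)),
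\]
where the coefficients are $\zz/2$ and the composite isomorphism is $f_1^*$.

Let $B_1$ be the closure of $B\setminus B_0$. The closure of $M_1\setminus W_1$ is the union of $H(B_1,B_1\cap\partial B)$ and the closure of $C\setminus B$. So $f_1$ maps it into the closure of $C\setminus B_0$, which lies in $U_2\cup\dots\cup U_k$. Thus it is covered by the $k-1$ open sets $f_1^{-1}(U_i)$, $i\ge2$, and $\gD(M_1)$ vanishes on each of them. Apply the inductive hypothesis to $(M_1,W_1)$ and compose the resulting map $N\to M_1$ with $f_1$.

It remains to check that the passage from $(M,W)$ to $(M_1,W_1)$ respects the chosen extra property. For (2) this is Lemma~\ref{l:hyp}, and for (3) it is Lemma~\ref{l:covers}. For (1), use Gromov's blocks through dimension $n+1$. Then $H(B\times I,\ \partial B\times I\cup B\times0)$ is a cobordism, relative to the boundary, from $B$ to $H(B,\partial B)$.
\end{proof}

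\paragraph{The transfer in dimension $\boldsymbol 6$.}
In a closed oriented $6$-manifold, $\delta(\gD)$ is dual to a torsion class in $H_1$, and pulling back to a finite cover corresponds to the transfer. We need the following relative of the principal ideal theorem of group theory.

\begin{lemma}\label{l:transfer}
Let $\pi$ be a finitely generated group, let $y\in H_1(\pi;\zz)$ have finite order, and let $q$ be a power of $2$. Then the transfer of $y$ to some subgroup of finite index is divisible by $q$.
\end{lemma}

\begin{proof}
If the transfer is $2y'$, then $y'$ again has finite order. So it suffices to treat $q=2$. Let $m$ be a power of $2$ which does not divide the order of $y$. Put $G=H_1(\pi;\zz/m)$ and $\pi'=\Ker(\pi\to G)$.

Suppose the transfer of $y$ to $\pi'$ is not divisible by $2$. Then some class in $H^1(\pi';\ff)$ has a corestriction $a\in H^1(\pi;\ff)$ with $a(y)=1$. Under Shapiro's isomorphism $H^1(\pi';\ff)\cong H^1(\pi;\ff[G])$, corestriction is induced by the augmentation. So $a$ is the augmentation of a map $D:\pi\to\ff[G]$ with $D(gh)=Dg+g\,Dh$.

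We define homomorphisms $\chi_e$, for $1\le e\le m$, from $\pi$ to the units of $\ff[t]/(t^e)$. This unit group is abelian of exponent dividing $m$, so each $\chi_e$ induces a ring homomorphism on $\ff[G]$. Let $\chi_1$ be trivial, and put
\[
\chi_{e+1}(g)=1+t\,\chi_e(Dg)\pmod{t^{e+1}}.
\]
By induction, $\chi_{e+1}\equiv\chi_e \pmod{t^e}$. Therefore
\[
\chi_{e+1}(gh)=\chi_{e+1}(g)+t\,\chi_e(g)\chi_e(Dh)=\chi_{e+1}(g)\chi_{e+1}(h),
\]
as required. Now $\chi_m(y)=1+t+\cdots$ has order exactly $m$ in $\ff[t]/(t^m)$. This contradicts the choice of $m$.
\end{proof}

\paragraph{Plugs in dimension $\boldsymbol 4$.}
Given a homomorphism defined on the fundamental group of a space, call a loop \emph{dead} if its conjugacy class lies in the kernel. Call a subspace dead if all of its loops are. The commutator argument in the next proof is borrowed from the literature on torus surgeries \cite{fps,bk}.

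\begin{lemma}\label{l:plug}
Let $F$ be a closed orientable surface of genus $g\ge2$ and $a\subset F$ a nonseparating simple closed curve. There is a compact, orientable, aspherical, smooth $4$-manifold $E$ with incompressible boundary $F\times S^1$ such that $a$ normally generates $\pi_1(E)$.
\end{lemma}

We call $E$ a \emph{plug} and $a$ its \emph{trigger}.

\begin{proof}
Extend $a=a_1$ to a standard system of curves $a_1,b_1,\dots,a_g,b_g$ on $F$. Let $F'$ have genus $2$, with standard system $c_1,d_1,c_2,d_2$. For a curve $\gamma$ in either system, let $\gamma^*$ be the one that it crosses. Give both surfaces nonpositively curved metrics in which these curves are geodesics with flat neighborhoods. (Join flat square tori cyclically along a short slit and smooth the two cone points.)

Consider the following tori in $F\times F'$, each with one factor underlined:
\begin{gather*}
b_1\times\underline{c_1},\qquad b_1\times\underline{d_1},\qquad \underline{b_1}\times c_2;\\
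\underline{a_i}\times c_1,\qquad \underline{b_i}\times c_1\qquad(2\le i\le g);\\
a_2\times\underline{c_2},\qquad a_2\times\underline{d_2}.
\end{gather*}
For different tori use different parallel geodesic copies of the curves. The list never contains both $\gamma\times\eta$ and $\gamma^*\times\eta^*$, so the tori are disjoint. Choose $q_0\in F'$ off all the curves. Let $D$ be the exterior of the union of the tori and $F\times q_0$.

In the universal cover of $F\times F'$, these surfaces lift to a locally finite family of disjoint totally geodesic planes. The distance from a generic point has just one critical point on each plane, a nondegenerate minimum. By Morse theory, the complement of the planes is homotopy equivalent to a wedge of circles, namely their meridians. So $D$ is aspherical and the meridians have infinite order. As the surfaces are incompressible in $F\times F'$, it follows that $\partial D$ is incompressible.

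The torus $\gamma\times\eta$ contributes a component $\gamma\times\eta\times m$ to $\partial D$, where $m$ is its meridian. Glue to it the product of a circle and a trefoil exterior. Match the meridian of the knot with $m$, the longitude with the underlined factor, and the circle with the other factor. The resulting manifold $E$ is orientable and aspherical, with incompressible boundary $F\times S^1$.

For a standard curve $\gamma\subset F$, the loops $\gamma\times q$ with $q$ generic are all freely homotopic in $D$. To see this, take a copy of $\gamma$ not used in the tori. As $q$ moves, it need only avoid $q_0$ and those $\eta$ for which $\gamma^*\times\eta$ is listed. These $\eta$ are distinct members of a standard system, so they do not separate $F'$. The same reasoning applies to the loops $p\times\eta$. Thus it makes sense to say that a standard curve is dead.

The torus $\gamma^*\times\eta^*$ meets the deleted surfaces in a single point, which lies on $\gamma\times\eta$. So the meridian $m$ of $\gamma\times\eta$ is a commutator of loops freely homotopic to $\gamma^*$ and $\eta^*$. If either of these is dead, then so is $m$, hence so is the trefoil exterior, and hence so is the underlined factor.

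Suppose $a_1$ is dead. The first row of the list kills $c_1,d_1,b_1$. Since $d_1$ is dead, the second row kills $a_i,b_i$ for $i\ge2$. Since $b_2$ is dead, the third row kills $c_2,d_2$. Along the way all the trefoil exteriors and all the meridians of the tori die. What remains of $\pi_1(E)$ is a quotient of $\pi_1(F\times(F'\setminus q_0))$ in which all standard curves are dead, and such a quotient is trivial.
\end{proof}

Plugs give a variant of Gromov's filling of a double. Let $A$ be a compact connected orientable aspherical $3$-manifold with connected incompressible boundary. Let $F_0,\dots,F_r\subset\Int A$ be disjoint, closed, separating, incompressible surfaces of genus $\ge2$, with $F_0$ cutting off a collar of $\partial A$ that misses the others. Define $A^+$ by removing from $A\times[0,1]$ a tubular neighborhood of each $F_i\times\frac12$ and inserting a plug, with any trigger. The boundary of $A^+$ is the double of $A$.

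\begin{lemma}\label{l:double}
$A^+$ is aspherical and has incompressible boundary. If its boundary and its plugs are dead, then it is dead.
\end{lemma}

\begin{proof}
The complement of the surfaces $F_i\times\frac12$ is homotopy equivalent to a graph of spaces. The vertex spaces are $A\times0$ and $A\times1$. The edge spaces are the components of $A\setminus\bigcup F_i$, which are aspherical and incompressible in $A$. So the complement is aspherical. The double of $A$ corresponds to the subgraph whose only edge is the collar of $\partial A$, so it is incompressible. The meridian of $F_i\times\frac12$ maps to an essential loop in the graph, and $\pi_1(F_i)$ injects into $\pi_1(A)$. Hence $F_i\times S^1$ is incompressible as well, and the gluing lemma applies. The last assertion holds because the plugs contain the meridians and $\pi_1(A\times[0,1])$ is carried by the boundary.
\end{proof}

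\paragraph{The $\boldsymbol 4$-manifold.}
The plan is to use plugs to spread the effect of one Higman group through an entire hyperbolization.

\begin{proposition}\label{p:four}
There is a closed aspherical $4$-manifold $N$ with $\gD(N)\ne0$ whose fundamental group has no nontrivial finite quotient.
\end{proposition}

\begin{proof}
\emph{The blocks.} Add a handle to each triangle in the boundary of a tetrahedron, to get a surface $S$ of genus $4$. It is the union of four punctured tori, its \emph{faces}. Fix a nonseparating \emph{handle curve} in each face. By \cite[Theorem~1.1]{myers}, there are four disjoint proper arcs in the $3$-ball whose exterior $Q$ is irreducible with incompressible boundary. Then $Q$ is aspherical and $\pi_1(Q)$ is normally generated by $\pi_1(\partial Q)$. Identify $\partial Q$ with $S$.

Given a $4$-complex, barycentrically subdivide its $3$-skeleton. The vertices of the subdivision are labeled $0,1,2,3$ by dimension. As in \cite[\S1]{dj}, use the labels to replace each small tetrahedron by a copy of $Q$ and each small triangle by a face of $S$. By the first assertion of Lemma~\ref{l:rel}, this defines admissible blocks over the simplices of dimension $\le3$.

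If $\gs$ is a $4$-simplex, a transposition of two vertices acts as a reflection on $h(\partial\gs)$. So $h(\partial\gs)$ is the double of a manifold $A$ which is a union of copies of $Q$. By Lemma~\ref{l:rel}, $A$ is aspherical, and $\partial A$ and the copies of $Q$ are incompressible in it. Put $h(\gs)=A^+$, where the surfaces are a parallel copy of $\partial A$ and, inside each copy of $Q$, a parallel copy of $\partial Q$. Lemma~\ref{l:double} shows that this is an admissible block. The triggers will be chosen below.

\smallskip
\emph{The manifold.} Let $\Omega$ be Freedman's contractible $4$-manifold bounded by the Poincar\'e sphere \cite[\S9.3]{fq}. Add a collar to it, and let $W$ be the boundary connected sum of the result with the Higman handlebody $P^4$. Let $V\subset\partial W$ be a solid torus with core $w$, and let $L$ be the closure of $\partial W\setminus V$. Regard $V=S^1\times D^2$ as the double of a half $V_+$ along an annulus $V_0$ containing $w$.

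Choose a compact simply connected PL $4$-manifold $B$ with $\partial B=\partial W$. Triangulate it so that $V_0$, $V_+$ and $V$ are subcomplexes and the reflection of $V$ is simplicial. Put
\[
R:=W\cup_LH(B,L).
\]
This is an aspherical $4$-manifold, by Lemma~\ref{l:rel}. For $J=V_0$, $V_+$ or $V$, write $J^\#=J\cup H(J,J\cap L)\subset R$, where the first term lies in $\partial W$. Then $\partial R=V^\#$ is the double of $A_0:=V_+^\#$ along $\partial A_0=V_0^\#$. The surface $\partial A_0$ is a torus with handles added, and $w$ is a nonseparating curve on it.

By Lemma~\ref{l:rel}, $J^\#$ is aspherical and $J$ is incompressible in it. Since $w$ has infinite order, $J$ is also incompressible in $W$. So $J^\#$ is incompressible in $W\cup_JJ^\#=W\cup H(J,J\cap L)$, which is incompressible in $R$ by Lemma~\ref{l:rel}. In particular, $R$ and $A_0$ both have incompressible boundary. Form $A_0^+$ using the single surface parallel to $\partial A_0$, with trigger $w$. Then
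\[
N:=R\cup A_0^+
\]
is a closed aspherical $4$-manifold. It is PL outside $\Int\Omega$. The relative class $\gD(\Omega,\partial\Omega)$ is given by $\mu(\partial\Omega)=1$, so $\gD(N)\ne0$ by additivity \cite[\S10.2B]{fq}.

\smallskip
\emph{The triggers.} Let $Q_1,Q_2,\dots$ be the copies of $Q$ in $H(B,L)$. Some have a corner truncated, which we take to miss the handle curves and the plugs. Any two $4$-simplices of $B\cup c(L)$ are joined by a chain of adjacent ones. So we can order the $Q_i$ in such a way that $Q_1$ has a face in $\partial A_0$ and each later $Q_i$ shares a face with an earlier one. Let $\gamma_i$ be the handle curve in such a face of $Q_i$.

In a $4$-block $A^+$, each surface parallel to a $\partial Q$ corresponds to two mirror copies $Q_i$ and $Q_j$ in $\partial A^+$, say with $i<j$. Its pushoff into the boundary of the plug is homotopic both to $\partial Q_i$ and to $\partial Q_j$. Give this plug the trigger $\gamma_i$. For the surface parallel to $\partial A$, take any handle curve as trigger.

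\smallskip
\emph{Finite quotients.} Consider a homomorphism from $\pi_1(N)$ to a finite group. Then $W$ is dead, since $\pi_1(W)$ is Higman's group. So $w$ is dead, hence so is the plug in $A_0^+$, and hence so is $\partial A_0$.

Suppose that $Q_1,\dots,Q_{j-1}$ are dead. Then $\gamma_1,\dots,\gamma_j$ are dead. Now $Q_j$ lies in the boundary of some $4$-block, and the corresponding plug has trigger $\gamma_i$ with $i\le j$. So this plug is dead, hence so is $\partial Q_j$, and hence so is $Q_j$. By induction all the $Q_j$ are dead, and therefore all the plugs are dead.

The fundamental group of $W\cup\bigcup Q_j$, modulo the groups of $W$ and of the $Q_j$, is that of the $3$-skeleton of $B\cup c(L)$. This is trivial, since $B$ is simply connected and $L$ is connected. So $W\cup\bigcup Q_j$ is dead. Finally, $N$ is obtained from this space by attaching $A_0^+$ and the $4$-blocks along their connected boundaries, and these are dead by Lemma~\ref{l:double}. So the homomorphism is trivial.
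\end{proof}

\begin{proof}[Proof of the Main Theorem]
(i) The manifold of Proposition~\ref{p:four} has no PL structure, and it is its own only connected finite cover. By the Poincar\'e Conjecture, every triangulation of a $4$-manifold is PL. This settles $n=4$.

For $n\ge7$, take the simply connected manifold $M$ of Lemma~\ref{l:models}(i). Apply the Hyperbolization Theorem with $W=\emptyset$ and property (3). The class $\sq(\gD(N))=f^*\sq(\gD(M))$ has degree $5<n$, so it is nonzero in every finite cover of $N$. By (A), none of these covers can be triangulated.

(ii) Suppose \eqref{star} holds. Apply the same argument to the manifold of Lemma~\ref{l:models}(ii), using $\delta(\gD)$ and (B) in place of $\sq(\gD)$ and (A).

Suppose \eqref{star} fails. After passing to an odd multiple, we have $\Sigma\in\theh$ with $\mu(\Sigma)=1$ whose order $q$ is a power of $2$. Let $M$ be a closed $6$-manifold, which we may assume to be connected and oriented. By Poincar\'e duality and Lemma~\ref{l:transfer}, there is a finite cover $M'$ in which $\delta(\gD(M'))$ is divisible by $q$. The homomorphism $\zz\to\theh$ with $1\mapsto\Sigma$ covers the identity of $\zz/2$. By naturality of Bocksteins, $\beta(\gD(M'))$ is the image of $\delta(\gD(M'))$ under the coefficient homomorphism $\zz\to\Ker\mu$ with $1\mapsto2\Sigma$. This homomorphism is annihilated by $q$. So $\beta(\gD(M'))=0$, and $M'$ can be triangulated.
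\end{proof}

\begin{remarks}
(a) We have not settled the question from \cite{dfl} of whether some closed aspherical $5$-manifold is itself nontriangulable. When $n=5$, the boundary of the manifold $U$ in the proof of the Hyperbolization Theorem may be a closed $4$-manifold, and then $\gD(U)=0$ does not provide a PL structure. An oriented $4$-dimensional version of the second part of the Corollary would suffice. Indeed, let $Y^4$ be closed, oriented and aspherical, with signature $0$ and $\gD\ne0$. Then $Y\sqcup Y$ is an oriented boundary. If it were the incompressible boundary of an oriented aspherical manifold, identifying the two copies of $Y$ would give an aspherical $5$-manifold with $w_1\cup\gD\ne0$.

(b) Can the examples have word hyperbolic fundamental group? Suppose that some finite aspherical $2$-complex has a hyperbolic fundamental group $G$ which is not residually finite. Such a complex is constructed in the recent preprint \cite{oai}, which we use nowhere else. Under this hypothesis the answer is yes for every $n\ge7$.

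By Lemma~\ref{l:models}(i) and property (2), there is a closed orientable aspherical $(n-1)$-manifold $Y$ with hyperbolic fundamental group and $\sq(\gD(Y))\ne0$. Choose finitely many disjoint circles in $Y\times1$ which normally generate $\pi_1(Y)$ and which generate pairwise nonconjugate maximal cyclic subgroups. Along each, glue to $Y\times[0,1]$ an orientable $n$-dimensional thickening of the $2$-complex. Match the circle with a nontrivial element of $G$ that dies in all finite quotients. The resulting manifold $W$ is aspherical. The cyclic subgroups form a malnormal family in $\pi_1(Y)$, so the splitting of $\pi_1(W)$ is acylindrical, and $\pi_1(W)$ is hyperbolic by \cite{bf}. Apply the Hyperbolization Theorem, with property (2), to $W$ inside its double. We get a closed aspherical $N\supset W$ with hyperbolic fundamental group. Since $Y\times[0,1]$ lifts to every finite cover of $N$, every such cover has $\sq(\gD)\ne0$.

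(c) The reflection group trick of Davis \cite{davis} embeds a compact aspherical manifold $W$ as a retract of a closed aspherical manifold of the same dimension, provided that $\partial W$ is triangulated. In dimensions $\ge6$ this proviso can now be dropped. Apply the Hyperbolization Theorem to $W$ inside its double, and compose $f$ with the folding map.
\end{remarks}

\end{document}
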